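\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{tm}{Theorem}[section]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{pr}[tm]{Proposition}
\theoremstyle{definition}
\newtheorem{re}[tm]{Remark}
\newtheorem{df}[tm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ve}{\varepsilon}
\newcommand{\bx}{{\bf x}}
\newcommand{\bB}{{\bf B}}
\newcommand{\bw}{{\bf w}}

\begin{document}
\title{Sharp rates of convergence to equilibrium for rough differential
equations driven by fractional Brownian motion
\footnote{{\bf Mathematics Subject Classification}: 60L20, 60G22, 37A25, 60H07.
{\bf Keywords}: rough path, fractional Brownian motion, ergodicity, coupling.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
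We study how fast a dissipative equation driven by fractional Brownian motion
with Hurst parameter $H$ forgets its initial value.
Earlier general bounds are polynomial, with exponent below $1/8$.
Under H\"ormander's condition and a controllability assumption, we prove the bound
$\exp(-ct^{2\min\{H,1-H\}})$ in total variation for $H>1/4$,
and we show that this exponent is optimal.
The convergence is exponential for elliptic equations on Euclidean space
if $H\le 1/2$, and for Hairer's equations with additive noise for every $H\in(0,1)$.
On a compact manifold the densities converge with all their derivatives.
\end{abstract}

\section{Introduction and main result}

Let $M$ be either $\R^m$ or a compact connected submanifold of $\R^m$ without boundary,
and let $V_0,\ldots,V_d$ be vector fields on $M$.
Given a geometric rough path $\bx$ over $\R^d$, we write $\Phi_t(z,\bx)$ for the
solution at time $t$ of the rough differential equation
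\begin{equation}\label{rde}
dy_t=\sum_{i=1}^d V_i(y_t)\,dx^i_t+V_0(y_t)\,dt,\qquad y_0=z\in M.
\end{equation}
A {\it control} on $[0,T]$ is an element of
${\cal C}_T=\{h\in W^{1,2}([0,T],\R^d)\mid h_0=0\}$.
When the driver is a control, (\ref{rde}) is an ordinary differential equation.

Our random driver is a two-sided $d$-dimensional fractional Brownian motion (fBm)
$B=(B_t)_{t\in\R}$ with Hurst parameter $H$. Its natural lift is denoted by $\bB$.
The solution $y_t=\Phi_t(y_0,\bB)$ is not Markov, so we let
the initial value depend on the past of the noise, as in Hairer \cite{ha}.
We call $y_0$ {\it admissible} if it is a measurable function of $(B_s)_{s\le0}$
and of a random variable $U$ independent of $B$.
We denote by $\Pi_t$ the law of the whole future $(y_{t+s})_{s\ge0}$.
The problem is to find the speed at which $\Pi_t$ converges.

We make two assumptions. In the first one, $C_1$ and $C_2$ are positive constants.

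\medskip\noindent
{\bf (H1)}: One of the following holds.
\begin{itemize}
\item[(a)] $H>1/4$, $M=\R^m$, and $V_1,\ldots,V_d$ are of $C_b^\infty$.
The drift $V_0$ is smooth and globally Lipschitz, and $\la V_0(z),z\ra\le C_1-C_2|z|^2$.
\item[(b)] $H>1/4$, $M$ is compact, and $V_0,\ldots,V_d$ are smooth.
\item[(c)] $H\in(0,1)$, $M=\R^m$, and $V_1,\ldots,V_d$ are constant and span $\R^m$.
The drift $V_0$ is of $C^1$, has polynomial growth, and satisfies
$\la V_0(z)-V_0(z'),z-z'\ra\le C_1-C_2|z-z'|^2$.
\end{itemize}
{\bf (H2)}: At every $z\in M$, the fields $V_1,\ldots,V_d$ and the Lie brackets of
length at least two of $V_0,\ldots,V_d$ span $T_zM$.
Moreover, for all $z,z'\in M$ there are $T>0$ and $h,h'\in{\cal C}_T$ with
$\Phi_T(z,h)=\Phi_T(z',h')$.

\begin{re}
We call the equation {\it elliptic} if $V_1,\ldots,V_d$ alone span every tangent space.
Then every smooth curve in $M$ is a controlled trajectory, and {\bf (H2)} holds.
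This covers case (c), where no brackets are needed.
\end{re}

Here is our main result. Its proof is completed in Subsection \ref{subsec.proof}.

\begin{tm}\label{tm.main}
Assume {\bf (H1)} and {\bf (H2)}, and set $\gamma=2\min\{H,1-H\}$.

\noindent{\rm (1)}
There are a shift-invariant probability measure $\Pi$ on $C([0,\infty),M)$ and
constants $c,C>0$ such that, for every admissible $y_0$ and every $t\ge0$,
\begin{equation}\label{main.ineq}
\|\Pi_t-\Pi\|_{TV}\le C\exp(-ct^\gamma)+\PP(|y_0|>e^{ct}).
\end{equation}
{\rm (2)} One can take $\gamma=1$ in each of the following cases:
\begin{itemize}
\item[\rm (i)] $H\le1/2$, the equation is elliptic, and $H^1(M;\R)=0$
(for instance, $M=\R^m$);
\item[\rm (ii)] $H\le1/2$, {\rm (a)} or {\rm (b)} holds, and the brackets of length
at least two alone span every tangent space;
\item[\rm (iii)] $H>1/2$, {\rm (c)} holds, and $\nabla V_0$ is bounded.
\end{itemize}
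{\rm (3)} In case {\rm (b)}, $y_t$ has a smooth density $p_t$ for $t\ge1$, and the
one-time marginal of $\Pi$ has a smooth density $p$. With $\gamma$ as in {\rm (1)} or {\rm (2)},
we have $\|p_t-p\|_{C^k}\le C_k\exp(-ct^\gamma/2)$ for every $k$.
\end{tm}

The last term of (\ref{main.ineq}) is at most $e^{-ct}\E|y_0|$, and it always tends to zero.
In particular, every stationary solution with an admissible initial value has law $\Pi$.
The exponents are the best possible.

\begin{pr}\label{pr.opt}
For every $H\in(1/4,1)$ there is an elliptic equation satisfying {\bf (H1)} for which
(\ref{main.ineq}) fails with any $\gamma>2\min\{H,1-H\}$.
For $dy_t=-y_tdt+dB_t$ and every $H\in(0,1)$, it fails with any $\gamma>1$.
\end{pr}

The problem goes back to Hairer \cite{ha}, who treated additive noise.
He obtained the bound $t^{-\kappa}$ for every $\kappa<\sup_{a<H}a(1-2a)$,
a number which never exceeds $1/8$.
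The bound $t^{-1/8+\ve}$ was extended to elliptic multiplicative noise by
Fontbona and Panloup \cite{fp} ($H>1/2$, under a structural condition) and by
Deya, Panloup and Tindel \cite{dpt} ($H>1/3$).
Faster rates were proved for additive noise when the drift is close to contractive.
Panloup and Richard \cite{pr} obtained a stretched exponential rate when there is no
repulsive region. Li and Sieber \cite{ls} obtained an exponential rate when the
repulsion is small enough.
For hypoelliptic equations with $H>1/3$, Hairer and Pillai \cite{hp1,hp2} proved
uniqueness of the stationary solution, without a rate.
Stationary densities for additive noise were studied in \cite{lps}.

These works leave open whether the polynomial rate reflects the memory of the noise or only the
method of proof. As far as we know, this was undecided for general dissipative drifts
even with additive noise.
By (i) and (iii), the rate is exponential for all the equations of \cite{ha}.
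For the equations of \cite{dpt} with smooth coefficients, it is exponential if $H\le 1/2$
and at least $\exp(-ct^{2-2H})$ if $H>1/2$.

\begin{re}
As in the papers above, the past of the noise is averaged in $\Pi_t$.
The theorem does not assert fast convergence conditionally on that past.
Nor does it assert fast decay of correlations, which fails already for linear equations.
\end{re}

Our method resembles the doubling of the dimension by which Inahama \cite{in} proved
Malliavin differentiability for Gaussian rough differential equations.
He replaces a Cameron--Martin direction by an independent Gaussian path, freezes the
first path, and works in the second one alone.
We make a similar replacement for the direction along which two solutions are coupled.
The new point is that the second path can be taken out of the fBm itself,
with independent blocks.
For part (3) we use his estimate of Hilbert--Schmidt norms through Wiener chaos.

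Other ingredients have precedents, too.
Extracting an i.i.d.\ sequence from a stationary Gaussian process is used for
persistence problems in \cite{ff}. Markov chains in a random environment are coupled in
\cite{gr}. Minorization is derived from controllability in \cite{blmz,sh}.
Throughout the paper, $c$ and $C$ denote positive constants that do not depend on $t$ or $y_0$.

\section{Heuristics}

This section explains the strategy and the value of $\gamma$.
It is informal, and the proofs do not rely on it.

To compare two solutions, one drives them by $B$ and $B+h$, where the Cameron--Martin path
$h$ is designed to make them meet.
In \cite{ha,fp,dpt}, $h$ is built step by step, conditionally on the past.
Each attempt changes the conditional law of the entire future, and this effect
fades only polynomially.

We replace $h$ by an independent Gaussian path.
Take finitely many smooth paths $g=(g_1,\ldots,g_N)$ that move only during $[0,T]$, and set
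\[
b_s=\ve\sum_{k=1}^n \xi_k\cdot g(s-t_k),
\]
where $\xi_1,\ldots,\xi_n$ are independent standard normal vectors in $\R^N$.
If the covariance of $b$ is dominated by that of $B$, then $B=w+b$ with $w$ independent of $b$.
The solution is now a functional of the $2d$-dimensional process $(w,b)$.
Freeze $w$. Then $(y_{t_k})_k$ is a time-inhomogeneous Markov chain, and all the memory
is in $w$. The two solutions share $w$, so an attempt has no effect on the later noise.
If a fixed fraction of the $n$ attempts have a fixed chance of success,
the probability of total failure is exponentially small in $n$.

There are two limitations.
First, if $g(T)\neq0$, then $b_t$ has variance of order $n$, while $B_t$ has variance $t^{2H}$.
So $n\lesssim t^{2H}$, which is a restriction when $H<1/2$.
Second, a linear path on $[0,t]$ has squared Cameron--Martin norm of order $t^{2-2H}$.
So $w$ can be unfavourable throughout $[0,t]$ with probability about $\exp(-Ct^{2-2H})$,
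which matters when $H>1/2$.
These are the two values of $\gamma$.
The first limitation disappears if the solutions can be merged using paths with $g(T)=0$,
as in cases (i) and (ii).
The second disappears if every $w$ is favourable, as in case (iii).

\section{Splitting of the noise}

This section concerns only the Gaussian process.
For $|s|<1/2$ and $f:\R\to\R^d$, set $|f|_s^2=\int|\hat f(\lambda)|^2|\lambda|^{2s}d\lambda$,
where the Fourier transform is unitary. The norms $|\cdot|_s$ and $|\cdot|_{-s}$ are dual.
There is $c_H>0$ such that, for compactly supported step functions $f$,
\begin{equation}\label{var.eq}
{\rm Var}\Bigl(\int f\cdot dB\Bigr)=c_H|f|^2_{1/2-H}.
\end{equation}

\begin{lm}\label{lm.split}
Let $(u_j)$ be a finite or countable family of continuous compactly supported functions such that
$|\sum_ja_ju_j|^2_{H-1/2}\le c_H\sum_ja_j^2$ for all finite linear combinations.
Let $b_t=\sum_j\xi_j\int_0^tu_j(s)ds$ with independent standard normal $\xi_j$.
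Then there is a continuous centered Gaussian process $w$, independent of $(\xi_j)$,
such that $w+b$ is a two-sided fBm.
\end{lm}

\begin{proof}
By duality, $\sum_j\la f,u_j\ra_{L^2}^2\le c_H|f|^2_{1/2-H}$.
By (\ref{var.eq}), the covariance of $B$ minus that of $b$ is therefore nonnegative definite.
Let $w$ have this covariance. The variances of its increments are at most those of $B$,
so it has a continuous version.
\end{proof}

Fix an integer $T\ge1$ and controls $g_1,\ldots,g_N$ with $\dot g_j\in C_c^\infty(0,T)$.
We extend them to $\R$ as constants on each side of $[0,T]$, and write
$a\cdot g=\sum_ja_jg_j$ for $a\in\R^N$.
For a large time $t$ we choose a spacing $\ell$ according to one of three regimes:
\begin{itemize}
\item[(A)] $H\ge1/2$ and $\ell=2T$;
\item[(B)] $H<1/2$, $g_j(T)=0$ for all $j$, and $\ell=2T$;
\item[(C)] $H<1/2$ and $\ell=2T\lceil t^{1-2H}\rceil$.
\end{itemize}
Set $n=\lfloor t/(4\ell)\rfloor$ and $t_k=\lceil t/2\rceil+(k-1)\ell$ for $1\le k\le n$.
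The blocks $[t_k,t_k+T]$ are disjoint and lie in $[t/2,t]$.

\begin{pr}\label{pr.split}
In each regime there is $\ve\in(0,1]$, independent of $t$, such that fBm can be realized as
\begin{equation}\label{split.eq}
B_s=w_s+\ve\sum_{k=1}^n\xi_k\cdot g(s-t_k)\qquad(s\in\R),
\end{equation}
where $w,\xi_1,\ldots,\xi_n$ are independent and each $\xi_k$ is standard normal in $\R^N$.
\end{pr}

\begin{proof}
For $a_1,\ldots,a_n\in\R^N$, let $G=\sum_ka_k\cdot g(\cdot-t_k)$ and $u=\dot G$.
By Lemma \ref{lm.split}, it suffices to show $|u|^2_{H-1/2}\le C\sum_k|a_k|^2$.

In regime (A) we have $|u|_{H-1/2}\le\|u\|_{W^{1,2}(\R)}$, and the summands of $u$ have
disjoint supports. In regime (B) we have $|u|_{H-1/2}\le\|G\|_{W^{1,2}(\R)}$,
and the summands of $G$ have disjoint supports. In regime (C),
\[
|u|^2_{H-1/2}=C\iint\frac{\la u(r),u(r')\ra}{|r-r'|^{2H}}\,dr\,dr'
\le C\sum_k|a_k|^2+C\sum_{k\ne k'}\frac{|a_k||a_{k'}|}{(\ell|k-k'|)^{2H}}.
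\]
The last sum is at most $C\ell^{-2H}n^{1-2H}\sum_k|a_k|^2$,
and $\ell^{-2H}n^{1-2H}\le t^{1-2H}/\ell\le1$.
\end{proof}

We also need a bound on the dependence between blocks of $B$.
We use the following inequality of Chen, Dafnis and Paouris \cite{cdp}.
Let $(X_1,\ldots,X_n)$ be a centered Gaussian vector with finite-dimensional components.
Suppose that its covariance matrix is at most $\Lambda$ times its block-diagonal part.
Then $\E\prod_kf_k(X_k)\le\prod_k\E[f_k(X_k)^\Lambda]^{1/\Lambda}$ for all measurable $f_k\ge0$.

\begin{pr}\label{pr.dec}
For $t\ge1$, set $\Lambda=2$ if $H\le1/2$ and $\Lambda=Ct^{2H-1}$ if $H>1/2$,
where $C\ge1$ is large enough.
Let $I_1,\ldots,I_n\subset[0,t]$ be intervals of length at least one with disjoint interiors.
If $F_k\ge0$ is a measurable function of the increments of $B$ on $I_k$, then
\[
\E\prod_kF_k\le\prod_k\E[F_k^\Lambda]^{1/\Lambda}.
\]
\end{pr}

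\begin{proof}
We may assume that each $F_k$ depends on finitely many increments.
The general case follows by martingale convergence, Fatou's lemma and Jensen's inequality.
So it suffices to show $|f|^2_{1/2-H}\le\Lambda\sum_k|f_k|^2_{1/2-H}$ when $f=\sum_kf_k$ and
$f_k$ is a step function supported in $I_k$.
This is clear for $H=1/2$. Otherwise set $s=|H-1/2|$ and recall that
\[
|\varphi|_s^2=C_s\iint\frac{|\varphi(r)-\varphi(r')|^2}{|r-r'|^{1+2s}}\,dr\,dr'.
\]
If $H<1/2$, the claim holds because, for almost every $(r,r')$,
at most two of the differences $f_k(r)-f_k(r')$ are nonzero.

Let $H>1/2$ and $\chi_k=(1-{\rm dist}(\cdot,I_k))_+$. Let $\varphi$ be a Schwartz function.
In the double integral for $|\chi_k\varphi|_s^2$ we may restrict $r'$ to the support of $\chi_k$,
at the cost of a factor two. We write the difference in the integrand as
$\chi_k(r)(\varphi(r)-\varphi(r'))+\varphi(r')(\chi_k(r)-\chi_k(r'))$.
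Since the supports have bounded overlap, this gives
\[
\sum_k|\chi_k\varphi|_s^2\le C|\varphi|_s^2+C\|\varphi\|^2_{L^2(-1,t+1)}\le Ct^{2s}|\varphi|_s^2 .
\]
The last step uses H\"older's inequality and the Sobolev inequality
$\|\varphi\|_{L^{2/(1-2s)}}\le C|\varphi|_s$. Therefore
\[
\la f,\varphi\ra=\sum_k\la f_k,\chi_k\varphi\ra\le Ct^s\Bigl(\sum_k|f_k|_{-s}^2\Bigr)^{1/2}|\varphi|_s,
\]
and the claim follows by duality.
\end{proof}

\section{Rough paths and coupling}

In cases (a) and (b), fix $\alpha$ with $\max\{1/4,H/2\}<\alpha<\min\{H,1/2\}$.
Let $\Omega_T$ be the Polish space of geometric $\alpha$-H\"older rough paths on $[0,T]$,
and let $\|\bx\|$ be the homogeneous H\"older norm.
In case (c), $\Omega_T$ is the space of continuous paths starting at $0$ with the
supremum norm, and the lift of a path is the path itself.
Our reference for rough paths is Friz and Victoir \cite{fv}.

\subsection{Deterministic results on the solution map}

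The translation of $\bx\in\Omega_T$ by $h\in{\cal C}_T$ is written $\bx+h$.
It is jointly continuous in $(\bx,h)$. We identify $h$ with its lift ${\bf 0}+h$.
Set $\Theta(z)=(1+|z|^2)^{1/2}$.
Estimates of the following type appear in \cite{fp,dpt}.

\begin{lm}\label{lm.lyap}
Under {\bf (H1)} solutions do not explode. There are $\lambda>0$ and $q\ge1$ such that
\[
\Theta(\Phi_s(z,\bx))\le e^{-\lambda s}\Theta(z)+C(1+\|\bx\|)^q
\qquad(z\in M,\ \bx\in\Omega_1,\ 0\le s\le1).
\]
\end{lm}

\begin{proof}
Case (b) is trivial. In case (c), let $\sigma=[V_1,\ldots,V_d]$ and $\zeta=y-\sigma x$.
Then $\dot\zeta=V_0(\zeta+\sigma x)$, and hence
$\frac{d}{ds}\Theta(\zeta)\le-C_2\Theta(\zeta)+C+|V_0(\sigma x)|$. This suffices.

In case (a), let $\psi_{r,s}$ be the flow of the equation without drift.
If $\|\bx\|(s-r)^\alpha\le\eta\le1$, then
$|\psi_{r,s}(z)-z|+|\nabla\psi_{r,s}(z)-{\rm Id}|\le C\eta$ for all $z$
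(see \cite[Chapters 10--11]{fv}).
On such an interval $y_s=\psi_{r,s}(\zeta_s)$, where $\zeta_r=y_r$ and
$\dot\zeta_s=\nabla\psi_{r,s}(\zeta_s)^{-1}V_0(\psi_{r,s}(\zeta_s))$.
For small $\eta$ we have $|\dot\zeta-V_0(\zeta)|\le C\eta\Theta(\zeta)$, because $V_0$ is Lipschitz.
Fixing $\eta$ small enough, we get $\frac{d}{ds}\Theta(\zeta)\le C-\lambda\Theta(\zeta)$
with $\lambda=C_2/2$. Thus $\Theta(y_s)\le e^{-\lambda(s-r)}\Theta(y_r)+C$.
Finally, $[0,1]$ is covered by $C(1+\|\bx\|)^{1/\alpha}$ such intervals.
\end{proof}

Let $g_1,\ldots,g_N$ be smooth controls. The map $(z,\bx,a)\mapsto\Phi_T(z,\bx+a\cdot g)$
is continuous, and it has a jointly continuous derivative in $a$.
To see this, regard $a$ as an additional constant state variable, cut off the coefficients using
Lemma \ref{lm.lyap}, and use the continuity of the flow and its derivative in the driver
\cite[Chapters 11--12]{fv}.
We will apply the following standard lemma to such maps (compare \cite{blmz,sh}).

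\begin{lm}\label{lm.sub}
Let $P$ be a metric space and $M'$ a Riemannian manifold.
Let $F:P\times\R^N\to M'$ and $\partial_aF$ be continuous, and let $\partial_aF(p_0,a_0)$ be onto.
Then there are neighbourhoods $P_0$ of $p_0$ and $O$ of $F(p_0,a_0)$, and $c>0$,
such that for all $p\in P_0$:
\begin{itemize}
\item[\rm (1)] every point of $O$ equals $F(p,a)$ for some $a$ at which $\partial_aF(p,a)$ is onto;
\item[\rm (2)] the image under $F(p,\cdot)$ of Lebesgue measure on $\{|a-a_0|\le1\}$ is at least
$c$ times the volume measure of $O$.
\end{itemize}
\end{lm}

\begin{proof}
Choose a linear map $L$ such that $a\mapsto(F(p_0,a),La)$ has an invertible derivative at $a_0$.
By the inverse function theorem with parameters, for $p$ near $p_0$ the maps $a\mapsto(F(p,a),La)$
are diffeomorphisms on one small ball around $a_0$. Their Jacobians are uniformly bounded, and
their images contain a fixed product neighbourhood $O\times O'$. Both claims follow.
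\end{proof}

We treat two cases together. In the {\it free case}, ${\cal E}_T={\cal C}_T$.
In the {\it pinned case}, ${\cal E}_T=\{g\in{\cal C}_T\mid g_T=0\}$.
In both cases ${\cal D}_T=\{g\in{\cal E}_T\mid\dot g\in C_c^\infty(0,T)\}$ is dense in ${\cal E}_T$.
For a control $h$, let $y_s=\Phi_s(z,h)$ and $J_s=\nabla_z\Phi_s(z,h)$.
The differential of $\Phi_T(z,\cdot)$ at $h$ is
\begin{equation}\label{diff.eq}
g\mapsto J_T\sum_{i=1}^d\int_0^TJ_s^{-1}V_i(y_s)\,\dot g^i_s\,ds .
\end{equation}

\begin{df}
A control $h$ is {\it regular at $z$} if (\ref{diff.eq}) maps ${\cal E}_T$ onto $T_{y_T}M$.
Two points $z,z'$ {\it merge in time $T$} if there are $h,h'\in{\cal C}_T$,
regular at $z$ and $z'$ respectively, such that $h-h'\in{\cal E}_T$ and $\Phi_T(z,h)=\Phi_T(z',h')$.
\end{df}

A concatenation of controls is regular as soon as one of its pieces is.
By density, finitely many directions in ${\cal D}_T$ suffice for surjectivity.

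\begin{lm}\label{lm.merge}
Assume {\bf (H1)} and {\bf (H2)}. In the free case any two points merge in some time.
Under {\rm (i)} or {\rm (ii)} of Theorem \ref{tm.main}, the same holds in the pinned case.
\end{lm}

\begin{proof}
It is classical that the bracket condition of {\bf (H2)} at $z$ yields a control which is regular
at $z$ in the free case \cite{sj}.
(Alternatively, by Malliavin's theorem \cite[Section 2.3]{nu}, (\ref{diff.eq}) is onto along almost
every Brownian rough path, and hence along nearby smooth paths. For elliptic equations it is always onto.)
We steer $z$ and $z'$ to a common point and append such a control. This settles the free case.

We turn to the pinned case.

{\it Step 1: there is a regular control at each $z$.}
Regularity now means that $g\mapsto(\Phi_T(z,g),g_T)$ is a submersion into $M\times\R^d$.
This is the end-point map of the system with drift $(V_0,0)$ and fields $(V_i,\partial_i)$.
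Under (ii) that system satisfies the bracket condition, so the fact above applies.

Assume (i). For a control $h$, let ${\cal N}(h)$ be the linear space of those $\kappa\in\R^d$ for which
some $\nu\in T_z^*M$ satisfies
\[
\la\nu,J_s^{-1}V_i(y_s)\ra=\kappa_i\qquad(0\le s\le T,\ 1\le i\le d).
\]
By ellipticity, $\nu\ne0$ forces $\kappa\ne0$.
Hence, by (\ref{diff.eq}), ${\cal N}(h)\ne\{0\}$ whenever $h$ is not regular.
Suppose that no control is regular. Choose $h$ for which $\dim{\cal N}(h)$ is minimal, and
$0\ne\kappa\in{\cal N}(h)$.
Prolonging $h$ can only shrink ${\cal N}(h)$, so $\kappa\in{\cal N}(\tilde h)$ for every
prolongation $\tilde h$.

Every point of $M$ is reached by a prolongation. So there is a one-form $\omega$ on $M$
with $\omega(V_i)=\kappa_i$ for $1\le i\le d$. It is unique and smooth by ellipticity.
By uniqueness, $\omega(y_s)=\nu J_s^{-1}$ along every prolongation.
Continuing from any point with a constant velocity $\dot h=u$, we see that the Lie derivative
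of $\omega$ along $V_0+\sum_iu_iV_i$ vanishes for every $u\in\R^d$.
Cartan's formula for $V_1,\ldots,V_d$ gives $d\omega=0$. The same formula for $V_0$
then shows that $\omega(V_0)$ is constant.
Since $H^1(M;\R)=0$, we have $\omega=df$ for a function $f$.
Along a trajectory with $\dot h\equiv u$, the function $f$ changes at the constant rate
$\omega(V_0)+\la u,\kappa\ra$. This rate is nonzero for a suitable $u$.
But the trajectory is bounded by Lemma \ref{lm.lyap}, a contradiction.

{\it Step 2: merging.}
By Lemma \ref{lm.lyap} there is a compact set $K_0$ which every trajectory with $\dot h=0$ enters.
By Step 1, Lemma \ref{lm.sub} and compactness, there is $r>0$ with the following property.
For every $z\in K_0$ and some $T$, the range of $g\mapsto(\Phi_T(z,g),g_T)$ contains
the product of a point of $M$ and a ball of radius $r$ in $\R^d$.
Thus two trajectories at the same point of $K_0$ can be continued to a common point
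while $h-h'$ changes by any prescribed vector of length less than $r$.

Now steer $z$ and $z'$ to a common point by {\bf (H2)}.
Then alternate between returning to $K_0$ and the move just described.
After finitely many steps the two controls have the same terminal value.
Finally, append a common regular control.
\end{proof}

\subsection{Probabilistic results on the driving rough path}

We use the following facts from \cite[Chapter 15]{fv}. They are elementary in case (c).
The lifts of the dyadic piecewise linear approximations of $B$ converge to $\bB$ in $\Omega_T$
almost surely, $\|\bB\|$ has a Gaussian tail, and ${\bf 0}$ is in the support of the law of $\bB$.
We define the lift of any continuous path as this limit, when it exists.
By continuity of translation, adding a $C^1$ path $h$ preserves the existence of the lift
and translates the lift by $h$.

The {\it overlap} of two finite measures $\mu,\mu'$ is the total mass of $\mu\wedge\mu'$.

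\begin{lm}\label{lm.over}
Consider the free or the pinned case, and suppose that any two points merge.
Let $K\subset M$ be compact. Then there are an integer $T$, controls $g_1,\ldots,g_N\in{\cal D}_T$,
constants $R,\delta_0>0$ and a compact set ${\cal K}\subset\Omega_T$ with
$\PP(\bB\in{\cal K})\ge9/10$ such that the following holds.
For all $z,z'\in K$ and $\bx\in{\cal K}$, the images of Lebesgue measure on $\{|a|\le R\}$ under
\[
a\mapsto\Phi_T(z,\bx+a\cdot g)\qquad\mbox{and}\qquad a\mapsto\Phi_T(z',\bx+a\cdot g)
\]
have overlap at least $\delta_0$.
\end{lm}

\begin{proof}
The set of pairs that merge in a given time is open by Lemma \ref{lm.sub}, and it increases with
the time. So there is an integer $T$ such that all pairs in $K\times K$ merge in time $T-1$.

Let ${\cal A}$ be the set of $\bx\in\Omega_T$ such that ${\bf 0}$ is in the closure of
$\bx+{\cal C}_T$. We claim that $\bB\in{\cal A}$ almost surely.
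For an open neighbourhood $O$ of ${\bf 0}$, the event that $\bB+{\cal C}_T$ meets $O$ has positive
probability. It is invariant under translation by smooth Cameron--Martin paths, which are dense in the
Cameron--Martin space. By the zero-one law \cite[Section 2.5]{bo}, it has probability one.
A countable neighbourhood base now gives the claim.
We fix a compact set ${\cal K}\subset{\cal A}$ of probability at least $9/10$.

Say that a finite-dimensional space $E\subset{\cal D}_T$ {\it serves} $(z,z',\bx)$ if the two maps
\[
E\ni g\mapsto\Phi_T(z,\bx+g),\qquad E\ni g\mapsto\Phi_T(z',\bx+g)
\]
take a common value, each at a point where it is a submersion.
We show that every triple in $K\times K\times{\cal K}$ is served by some $E$.

Let $h,h'$ merge $z,z'$ in time $T$, with common end point $z_*$.
In the pinned case we use the last unit of time to arrange $h_T=h'_T=x_T$,
where $x$ is the first level of $\bx$.
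Choose $k_j\in{\cal C}_T$ with $\bx+k_j\to{\bf 0}$. Then $k_j(T)\to-x_T$.
In both cases, the distance in ${\cal C}_T$ from $k_j+h$ to ${\cal D}_T$ therefore tends to zero.
By continuity of translation, $h$ is in the closure of $\bx+{\cal D}_T$. So is $h'$.
Apply Lemma \ref{lm.sub} (1) at $h$ and at $h'$, with the rough path as the parameter.
It shows that both maps take the value $z_*$ at points of submersion, for a large enough $E$.

By Lemma \ref{lm.sub} (1) again, the set of triples served by $E$ is open. It increases with $E$.
So a single $E$ serves all of $K\times K\times{\cal K}$. Let $g_1,\ldots,g_N$ be a basis of it.
Lemma \ref{lm.sub} (2) gives $R$ and $\delta_0$ near each triple, and compactness makes them uniform.
\end{proof}

Next we show that the solution is in a fixed compact set at most of the attempts.
It is important that this set does not depend on the times $t_k$.

\begin{lm}\label{lm.return}
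There are a compact set $K\subset M$ and $c>0$ such that, for all $t\ge1$,
all integers $t_1<\cdots<t_n$ in $[t/2,t]$ and all random initial values $y_0$,
\[
\PP\bigl(|y_0|\le e^{ct},\ \#\{k\mid y_{t_k}\notin K\}>n/8\bigr)\le e^{-n/\Lambda}.
\]
\end{lm}

\begin{proof}
Set $\Psi=\Theta^{1/q}$, $\rho=e^{-\lambda/q}$ and $c=\lambda/2$.
Let $G_i$ be one plus the norm of $\bB$ on $[i,i+1]$.
Lemma \ref{lm.lyap} gives $\Psi(y_{i+1})\le\rho\Psi(y_i)+CG_i$.
If $|y_0|\le e^{ct}$, then $\rho^{t_k}\Psi(y_0)\le2$ for all $k$, and so
\[
\sum_k\Psi(y_{t_k})\le2n+C\sum_i\theta_iG_i,
\qquad\theta_i=(1-\rho)\sum_{k:\,t_k>i}\rho^{t_k-1-i}.
\]
Here $0\le\theta_i\le1$ and $\sum_i\theta_i\le n$.
By Proposition \ref{pr.dec} and Jensen's inequality,
\[
\E\exp\Bigl(\Lambda^{-1}\sum_i\theta_iG_i\Bigr)
\le\prod_i\E[e^{\theta_iG_0}]^{1/\Lambda}\le\E[e^{G_0}]^{n/\Lambda}.
\]
Hence $\sum_i\theta_iG_i\le(1+\log\E e^{G_0})n$ outside an event of probability $e^{-n/\Lambda}$.
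In that case $\sum_k\Psi(y_{t_k})\le R_0n$, where $R_0$ depends only on the equation and on $H$.
Take $K=\{z\in M\mid\Psi(z)\le8R_0\}$.
\end{proof}

The last lemma is needed only for part (3) of the theorem.
Its content is the uniformity over initial values correlated with the noise.
We prove it in Section \ref{sec.dens}.

\begin{lm}\label{lm.dens}
Assume {\rm (b)} and {\bf (H2)}. For every admissible $y_0$, $y_1$ has a smooth density $p_1$.
For every $k$, $\|p_1\|_{C^k}$ is bounded by a constant independent of $y_0$.
\end{lm}

\subsection{Proof of main theorem}\label{subsec.proof}

Let $y_0,y_0'$ be admissible, with auxiliary variables $U,U'$. We first prove
\begin{equation}\label{two.ineq}
\|\Pi_t-\Pi'_t\|_{TV}\le Ce^{-ct^\gamma}+\PP(|y_0|>e^{ct})+\PP(|y'_0|>e^{ct}).
\end{equation}
We may assume that $t$ is large.

\medskip\noindent{\it Step 1: the coupling.}
Suppose that $T$, $g$ and a regime have been chosen. Take $w$ from Proposition \ref{pr.split},
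and take $U,U'$ independent of it. The sum in (\ref{split.eq}) vanishes for $s\le0$.
So $y_0$ and $y_0'$ can be realized as functions of $(w,U,U')$.

We construct pairs $(\xi_k,\xi_k')$ recursively. We define $B$ and $B'$ by (\ref{split.eq})
with $(\xi_k)$ and $(\xi'_k)$ respectively, and with the same $w$.
Let $y$ and $y'$ be the corresponding solutions.
Let ${\cal F}_k$ be generated by $w,U,U'$ and the first $k$ pairs.
Write $\bw^k,\bB^k\in\Omega_T$ for the lifts of $w,B$ on the block $[t_k,t_k+T]$.
Then $y_{t_k}$, $y'_{t_k}$ and $\bw^k$ are ${\cal F}_{k-1}$-measurable, and
\begin{equation}\label{step.eq}
y_{t_k+T}=\Phi_T(y_{t_k},\bw^k+\ve\xi_k\cdot g),\qquad
y'_{t_k+T}=\Phi_T(y'_{t_k},\bw^k+\ve\xi'_k\cdot g).
\end{equation}

Given ${\cal F}_{k-1}$, we choose $(\xi_k,\xi_k')$ with standard normal marginals as follows.
If $y_{t_k}=y'_{t_k}$, we take $\xi_k'=\xi_k$.
Otherwise we sample the two points in (\ref{step.eq}) from the standard maximal coupling of their
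laws. We then sample $\xi_k$ and $\xi_k'$ from their conditional laws given the respective points.
All these kernels can be chosen measurably.
Each of the sequences $(\xi_k)$ and $(\xi'_k)$ is i.i.d.\ and independent of $(w,U,U')$.
So $B$ and $B'$ are fBms, and $y$ and $y'$ have the required laws.
The increments of $B$ and $B'$ agree after time $t$. Hence
$\|\Pi_t-\Pi'_t\|_{TV}\le\PP(y_t\ne y'_t)$.

Let $\delta\in(0,1)$. Let $A_k\in{\cal F}_{k-1}$ be events on which the two conditional laws in
(\ref{step.eq}) have overlap at least $\delta$, and set $S_k=\sum_{j\le k}1_{A_j}$.
Solutions that agree at the end of a block stay together. Therefore
$1_{\{y_{t_k+T}\ne y'_{t_k+T}\}}(1-\delta)^{-S_k}$ is a supermartingale with mean at most one, and
\begin{equation}\label{fail.ineq}
\|\Pi_t-\Pi'_t\|_{TV}\le(1-\delta)^{n/4}+\PP(S_n<n/4).
\end{equation}

\medskip\noindent{\it Step 2: the general case and cases {\rm (i)}, {\rm (ii)}.}
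In the general case we use free controls, with regime (A) if $H\ge1/2$ and regime (C) if $H<1/2$.
In cases (i) and (ii) we may assume $H<1/2$, and we use pinned controls with regime (B).
In each instance $n/\Lambda\ge ct^\gamma$ with the claimed $\gamma$.

Take $K$ from Lemma \ref{lm.return}. Then take $T,g,R,\delta_0,{\cal K}$ from Lemma \ref{lm.over},
which applies by Lemma \ref{lm.merge}.
Choose $R_1$ with $\PP(|\xi_1|>R_1)\le1/10$, and define
\[
{\cal K}'=\{\bx-a\cdot g\mid\bx\in{\cal K},\ |a|\le R_1\},\qquad
A_k=\{y_{t_k},y'_{t_k}\in K,\ \bw^k\in{\cal K}'\}.
\]
If $\bw^k=\bx-a\cdot g$, then $\bw^k+\ve\xi_k\cdot g=\bx+(\ve\xi_k-a)\cdot g$.
The density of $\ve\xi_k-a$ is bounded below on the ball of radius $R$, uniformly in $|a|\le R_1$.
So the overlap on $A_k$ is at least some $\delta>0$ independent of $t$.

The event $A_k$ occurs if $y_{t_k},y'_{t_k}\in K$, $\bB^k\in{\cal K}$ and $|\xi_k|\le R_1$.
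Proposition \ref{pr.dec} with $F_k=\exp(\Lambda^{-1}1_{\{\bB^k\notin{\cal K}\}})$ gives
\[
\PP\bigl(\#\{k\mid\bB^k\notin{\cal K}\}\ge n/4\bigr)
\le\exp\Bigl(\frac n\Lambda\Bigl(\frac{e-1}{10}-\frac14\Bigr)\Bigr)\le e^{-n/(20\Lambda)}.
\]
By independence, the same bound holds for $\#\{k\mid|\xi_k|>R_1\}$.
We apply Lemma \ref{lm.return} to $y$ and to $y'$.
Outside all these exceptional events, at most $n/4+n/4+n/8+n/8$ of the $A_k$ fail. Thus
\[
\PP(S_n<n/4)\le4e^{-n/(20\Lambda)}+\PP(|y_0|>e^{ct})+\PP(|y'_0|>e^{ct}).
\]
Together with (\ref{fail.ineq}), this proves (\ref{two.ineq}).

\medskip\noindent{\it Step 3: case {\rm (iii)}.}
Let $L=\|\nabla V_0\|_\infty$, and choose $\tau\in(0,1)$ with $e^{L\tau}\le3/2$.
Let $\chi$ be smooth and nondecreasing, equal to $0$ on $[0,1-\tau]$ and to $1$ near $1$.
We use regime (A) with $T=1$, $N=m$ and $a\cdot g=\chi\sigma^{-1}a$,
where $\sigma^{-1}$ is a right inverse of $\sigma=[V_1,\ldots,V_d]$.

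For any path $x$, set $F_z(a)=\Phi_1(z,x+a\cdot g)$.
Gronwall's inequality gives $\|\nabla F_z-{\rm Id}\|\le e^{L\tau}-1\le1/2$.
So $F_z$ is a diffeomorphism of $\R^m$ with Jacobian at most $(3/2)^m$,
and $|F_z^{-1}(v)|\le2|v-F_z(0)|$. Also $|F_z(0)-F_{z'}(0)|\le e^L|z-z'|$.
If $|z-z'|\le r$, the densities of $F_z(\ve\xi_1)$ and $F_{z'}(\ve\xi_1)$ are therefore bounded
below on the unit ball around $F_z(0)$. Their overlap is at least some $\delta(r)>0$,
whatever $x$ is.

Let $D=y-y'$. On $[t_k,t_{k+1}]$, set $a=\ve(\xi_k-\xi_k')$ and $Z_s=D_s-\chi(s-t_k)a$. Then
$|\dot Z-V_0(y'+Z)+V_0(y')|\le L|a|$, and so
\[
\frac{d}{ds}|Z|^2\le2C_1-C_2|Z|^2+L^2|a|^2/C_2 .
\]
Hence $|D_{t_{k+1}}|\le e^{-C_2}|D_{t_k}|+C(1+|\xi_k|+|\xi'_k|)$.
The same differential inequality holds with $a=0$ on $[0,t_1]$.
It gives $|D_{t_1}|\le C$ if $|y_0|,|y_0'|\le e^{ct}$ and $c\le C_2/4$. In that case
\[
\sum_k|D_{t_k}|\le Cn+C\sum_k(|\xi_k|+|\xi_k'|).
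\]
For a large constant $R_0$, the right side is at most $R_0n$ outside an event of probability $2e^{-n}$.
Then at least half of the events $A_k=\{|D_{t_k}|\le2R_0\}$ occur.
Since $n=\lfloor t/8\rfloor$, (\ref{fail.ineq}) gives (\ref{two.ineq}) with $\gamma=1$.

\medskip\noindent{\it Step 4: conclusion.}
Let $y^*$ start from a deterministic point, and let $\Pi^*_t$ be the associated laws.
By Lemma \ref{lm.lyap}, $\sup_r\E|y^*_r|<\infty$.
Moreover, $y_r^*$ is admissible for the fBm $B_{r+\cdot}-B_r$. So (\ref{two.ineq}) gives
\[
\|\Pi_t-\Pi^*_{t+r}\|_{TV}\le Ce^{-ct^\gamma}+\PP(|y_0|>e^{ct})\qquad(r\ge0).
\]
Taking $y=y^*$ shows that $\Pi_t^*$ converges in total variation. Its limit $\Pi$ is shift-invariant.
Letting $r\to\infty$ for a general $y$ proves (1) and (2).

For (3), we apply Lemma \ref{lm.dens} with the initial value $y_{t-1}$. It shows that $(p_t)_{t\ge1}$ is bounded
in every $C^k$. By (\ref{main.ineq}), $p_t$ converges in $L^1$ at the rate $e^{-ct^\gamma}$,
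and its limit $p$ is therefore smooth.
For $k'$ large enough we have $\|f\|_{C^k}\le C\|f\|_{L^1}^{1/2}\|f\|_{C^{k'}}^{1/2}$ on $M$.
Applying this to $p_t-p$ finishes the proof of Theorem \ref{tm.main}. \qed

\section{Proof of Lemma \ref{lm.dens}}\label{sec.dens}

We cannot differentiate $y_0$, so we again work in a part of the noise that is independent of it.
Extend the $V_i$ to compactly supported smooth fields on $\R^m$.
Let $\phi_s=\Phi_s(\cdot,\bB)$ for $0\le s\le1$, and write $\phi_s^*W=(\nabla\phi_s)^{-1}W(\phi_s)$.
In this section $R\ge1$ denotes a function of $\bB|_{[0,1]}$ with finite moments of all orders.
It may change from line to line, but it never depends on the starting point.

We quote two pathwise estimates. First, for each $n$,
\begin{equation}\label{flow.ineq}
\sup_{0\le s\le1}\,\sup_{z}\Bigl(|\nabla\phi_s(z)^{-1}|+\sum_{j=1}^n|\nabla^j\phi_s(z)|\Bigr)\le R .
\end{equation}
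For the Jacobian and its inverse this is the estimate of Cass, Litterer and Lyons \cite{cll},
whose bound does not involve $z$. Higher derivatives follow by variation of constants,
as in \cite[Section 4]{in}.

Second, take a smooth vector field $W$ on $M$, a point $z\in M$ and a unit covector $\nu\in T_z^*M$.
Set $f^W_s=\la\nu,(\phi_s^*W)(z)\ra$, so that
$df^W=\sum_{i\ge1}f^{[V_i,W]}dB^i+f^{[V_0,W]}ds$.
There are $r>0$ and $R$, independent of $z$ and $\nu$, such that
\begin{equation}\label{norris.ineq}
\|f^W\|_{C^\alpha}\le R,\qquad\max_{0\le i\le d}\|f^{[V_i,W]}\|_\infty\le R\,\|f^W\|_\infty^r .
\end{equation}
The second inequality is the deterministic Norris lemma of \cite[Section 3]{hp2} and
\cite[Section 5]{chlt}. Its constant is polynomial in $\|\bB\|$, in the controlled-path norms of the
integrands, and in the inverse of the modulus of $\theta$-H\"older roughness of $B$,
where $H<\theta<2\alpha$. The last quantity has all moments \cite[Section 5]{chlt}.
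The controlled-path norms are bounded by a polynomial in $\|\bB\|$ and the left side of
(\ref{flow.ineq}), uniformly in $z$ and $\nu$.

Let $\beta$ be a $d$-dimensional Brownian bridge on $[0,1]$, extended by zero.
Its Cameron--Martin space is ${\cal H}=W_0^{1,2}((0,1),\R^d)$. For $u\in{\cal H}$ we have
\[
|u|_{H-1/2}\le C(\|u\|_{L^1}+\|u\|_{W^{1,2}})\le C\|u\|_{\cal H}.
\]
By Lemma \ref{lm.split}, we can write $B=w+\ve\int_0^\cdot\beta_sds$ for some $\ve>0$,
with $w$ independent of $\beta$. The initial value $y_0$ is a function of $(w,U)$.
We freeze $(w,U)$ and regard $Y=y_1$ as a function of $\beta$.
We denote its derivatives by $D^nY$.

For a continuous path $u$,
\begin{equation}\label{pert.eq}
Y(\beta+u)=\phi_1(\zeta_1),\qquad
\dot\zeta_s=\ve\sum_{i=1}^d(\phi_s^*V_i)(\zeta_s)u^i_s,\quad\zeta_0=y_0 .
\end{equation}
This is the chain rule for smooth drivers, and it extends to rough ones by continuity.
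By (\ref{flow.ineq}), $Y$ is Fr\'echet smooth in $\beta$, and
$|D^nY\la u,\ldots,u\ra|\le R\|u\|_\infty^n$.

To pass to Hilbert--Schmidt norms we follow \cite{in}.
Let $\hat\beta$ be an independent copy of $\beta$, with expectation $\hat\E$.
Let $\hat\beta^J$ be the sum of the first $J$ terms of its expansion in an orthonormal basis
of ${\cal H}$, and set
\[
\Xi_n=D^nY\la\hat\beta^J,\ldots,\hat\beta^J\ra .
\]
This is a polynomial of degree $n$ in $J$ standard normal variables.
Its $n$th derivative is $n!$ times the restriction of $D^nY$ to the span of the first $J$ basis vectors.
The Gaussian Sobolev norms are equivalent on polynomials of degree $n$, with constants independent of $J$.
So the Hilbert--Schmidt norm of this restriction is at most
\[
C_n\hat\E[|\Xi_n|^2]^{1/2}\le C_nR\,\hat\E[\|\hat\beta\|_\infty^{2n}]^{1/2},
\]
where we used Jensen's inequality. Letting $J\to\infty$ gives $\|D^nY\|_{HS}\le R$.
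For almost every $(w,U)$, $Y$ is therefore smooth in $\beta$ in the sense of Malliavin calculus.
Its Sobolev norms have moments of all orders in $(w,U)$, bounded independently of $y_0$.

Next we bound the Malliavin matrix $\Gamma=DY(DY)^*$ from below.
By {\bf (H2)} and compactness, there are finitely many fields
$W=[V_{i_k},\ldots[V_{i_1},V_j]\ldots]$, with $j\ge1$ and $k\ge0$, such that $\max_W|f_0^W|\ge c$
for all $z$ and $\nu$. Iterating (\ref{norris.ineq}), we find $i\ge1$ with
$\|f^{V_i}\|_\infty\ge1/R$ and $\|f^{V_i}\|_{C^\alpha}\le R$.
Then $|f^{V_i}|\ge1/(2R)$ on an interval of length $\eta=(2R^2)^{-1/\alpha}$.
Testing against the tent function on this interval gives
\[
\sup_{\|u\|_{\cal H}\le1}\,\sum_{i=1}^d\int_0^1f_s^{V_i}u^i_s\,ds\ge\frac{\eta^{3/2}}{8R}.
\]
We use this with $z=y_0$. By (\ref{pert.eq}) and (\ref{flow.ineq}), it follows that
$\la v,\Gamma v\ra\ge|v|^2/R$ for all $v\in T_YM$.

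Let $\tilde\Gamma$ be the sum of $\Gamma$ and the orthogonal projection onto the normal space
of $M$ at $Y$. The range of $\Gamma$ is $T_YM$, so $|\tilde\Gamma^{-1}|\le R$.
For a smooth function $f$ and a smooth vector field $Z$ on $M$,
\[
(Zf)(Y)=\bigl\la D(f(Y)),(DY)^*\tilde\Gamma^{-1}Z(Y)\bigr\ra_{\cal H}.
\]
We integrate by parts in $\beta$ repeatedly, as in \cite[Section 2.1]{nu},
and then average over $(w,U)$ using H\"older's inequality. This gives
\[
|\E[(Z_1\cdots Z_kf)(y_1)]|\le C\|f\|_\infty
\]
for all smooth vector fields $Z_1,\ldots,Z_k$, with $C$ independent of $f$ and $y_0$.
The Sobolev embedding theorem now yields the lemma. \qed

\section{Proof of Proposition \ref{pr.opt}}

In each example it suffices to bound from below the total variation distance between the laws of
$y_t$ for two deterministic initial values.

For $dy_t=-y_tdt+dB_t$ on $\R$, started at $0$ and at $1$, these laws are Gaussian.
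They have the same variance, which is bounded in $t$, and their means differ by $e^{-t}$.
So the distance is at least $ce^{-t}$.

For $H\le1/2$, take $y_t=y_0+B_t$ on the circle $\R/2\pi{\mathbb Z}$.
Then $\E\cos y_t=e^{-t^{2H}/2}\cos y_0$.
For $y_0=0$ and $y_0=\pi$, the distance is at least $e^{-t^{2H}/2}$.
This example also shows that the topological condition in (i) cannot be dropped.

For $H>1/2$, take $M=\R$, $d=2$ and the Young equation
\[
dy_t=-y_t\,dt+dB^1_t+\sin(y_t)\,dB^2_t ,
\]
which is elliptic and satisfies (a). Let $y^\pm$ start from $\pm\pi$, driven by the same noise.
The flow preserves order, so the distance is at least
\begin{equation}\label{low.eq}
\PP(y_t^+>0)-\PP(y_t^->0)=\PP(y_t^-\le0<y_t^+).
\end{equation}
Fix $\kappa\in(1/2,H)$. Let $S$ be the set of paths $x$ on $[0,t+1]$ such that
$|x_s-x_r|\le A\sqrt{\log t}\,|s-r|^\kappa$ whenever $|s-r|\le1$.
By Fernique's theorem and a union bound, $\PP(B\in S)\ge1/2$ for a large constant $A$ and all $t\ge2$.

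Set $\theta=\log t$ and $h_s=(0,\theta s)$, and suppose that $B\in S+h$.
On an interval $[j/\theta,(j+1)/\theta]\subset[0,t+1]$, the rescaled solution
$\zeta_r=y_{(j+r)/\theta}$ satisfies
\[
d\zeta_r=\sin(\zeta_r)\,dr-\theta^{-1}\zeta_r\,dr+d\tilde x^1_r+\sin(\zeta_r)\,d\tilde x^2_r
\qquad(0\le r\le1),
\]
where the $\kappa$-H\"older norm of $\tilde x$ is at most $A(\log t)^{1/2-\kappa}$.
As $t\to\infty$, $\zeta$ is thus uniformly close to the solution of $\dot\zeta=\sin\zeta$,
for initial values in a bounded set.
The flow of the latter equation preserves $I_\pm=[\pm\pi-1,\pm\pi+1]$ and maps it into its
interior at time one.
For large $t$, induction on $j$ shows that $y^\pm_{j/\theta}\in I_\pm$, and that
$y^-<0<y^+$ on $[0,t]$.

By scaling, the squared Cameron--Martin norm of $h$ on $[0,t+1]$ is at most $C\theta^2t^{2-2H}$.
The set $S$ is symmetric, so the Cameron--Martin formula and Jensen's inequality give
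\[
\PP(B\in S+h)\ge\frac12\exp\bigl(-Ct^{2-2H}(\log t)^2\bigr).
\]
This is a lower bound for (\ref{low.eq}), and it rules out every $\gamma>2-2H$. \qed

\end{document}
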